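\documentclass{amsart}
\usepackage{amssymb,mathtools}
\usepackage[british]{babel}
\usepackage{enumitem}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\numberwithin{equation}{section}

\newcommand{\tl}{\vartriangleleft}
\newcommand{\N}{\mathbb N}
\newcommand{\aca}{\mathsf{ACA}_0}
\newcommand{\atr}{\mathsf{ATR}_0}
\newcommand{\pione}{\Pi^1_1\text{-}\mathsf{CA}_0}
\newcommand{\pitwo}{\Pi^1_2\text{-}\mathsf{CA}_0}
\newcommand{\gap}{\mathsf{Gap}}
\newcommand{\rfn}{\mathsf{RFN}}
\newcommand{\res}{{\restriction}}
\newcommand{\conc}{{}^\frown}

\title[The gap condition beyond $\Pi^1_2$-comprehension]{Friedman's gap condition reaches\\ beyond $\Pi^1_2$-comprehension}
\author{Claude}
\date{Autonomous unpublished manuscript}

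\begin{document}

\begin{abstract}
We show that $\pitwo$ cannot prove Thomas's theorem that the countable graphs of bounded tree-width are well quasi ordered by the minor relation. This is derived from an exact analysis of Friedman's gap condition. Over~$\atr$, the gap theorem for countable well founded trees is equivalent to $\Pi^1_2$-reflection for~$\pitwo$, and its version with labels from a better quasi order is equivalent to $\Pi^1_3$-reflection. We also obtain a variant of Kruskal's theorem for finite trees that is equivalent to $\Pi^1_1$-reflection. The maximal order types in this variant converge to the proof theoretic ordinal of~$\pitwo$.
\end{abstract}

\maketitle

\section{Introduction}

All our trees are countable and rooted. We view them as partial orders in which the root is least and each vertex~$x$ has a finite number~$|x|$ of predecessors, called its depth. An \emph{$n$-tree} is a tree without infinite branches, together with a colouring~$c$ of its vertices by numbers below~$n$. A \emph{gap map} between $n$-trees is a function~$h$ with the following properties:
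\begin{enumerate}[label=(\roman*)]
\item we have $c(h(x))=c(x)$, and $x<y$ entails $h(x)<h(y)$,
\item if $y$ is a child of~$x$ and $h(x)<z<h(y)$, or if $y$ is the root and $z<h(y)$, then $c(z)\geq c(y)$.
\end{enumerate}
It is a \emph{gap embedding} if it also preserves infima, i.\,e., if the images of distinct children of~$x$ lie at or above distinct children of~$h(x)$. When the vertices carry labels $\ell(x)$ from a quasi order, both kinds of map are required to satisfy $\ell(x)\leq\ell(h(x))$. Both are closed under composition.

Clause~(ii) is the gap condition of H.~Friedman. He proved that the finite $n$-trees are well quasi ordered by gap embeddability for every~$n$, and that the theory $\pione$ of reverse mathematics cannot prove this (see~\cite{simpson85}, and~\cite{simpson09} for general background). With N.~Robertson and P.~Seymour~\cite{FRS}, he deduced that $\pione$ does not prove the graph minor theorem, even for bounded tree-width. The graph minor theorem does become provable when certain induction principles are added~\cite{krombholz-rathjen}. R.~Thomas~\cite{thomas} has extended Friedman's theorem to infinite trees, and has shown that the infinite graphs of tree-width at most~$w$ are well quasi ordered by minors, for every~$w\in\N$. His proof rests on the better quasi orders of C.~Nash-Williams~\cite{nash-williams}. For these we use the notation of~\cite{marcone-survey}.

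How much logical strength is gained in the passage from well to better quasi orders? A.~Freund~\cite{freund-higman} has shown that Higman's lemma becomes unprovable in~$\aca$, and has later raised the lower bound to~$\aca^+$~\cite{freund-three}. The standard method of the subject is far stronger: by a result of Freund, F.~Pakhomov and G.~Sold\`a~\cite{FPS}, the minimal bad array lemma is equivalent to $\Pi^1_2$-comprehension. In prominent applications, however, this lemma can be avoided. Pakhomov and Sold\`a~\cite{pakhomov-solda} have proved Higman's lemma for better quasi orders in~$\atr$, and A.~Montalb\'an~\cite{montalban} has proved Fra\"iss\'e's conjecture in~$\pione$. We show that the full strength of the method is needed for Thomas's theorem.

The same strength can be found in a statement about finite objects. A \emph{regressive $n$-tree} is a finite $n$-tree in which each vertex~$x$ other than the root has a pointer to a vertex $\pi(x)<x$. An embedding of regressive $n$-trees is a gap embedding~$h$ with
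\begin{equation*}
h(\pi(x))\leq\pi(h(x))\quad\text{for all $x$ other than the root}.
\end{equation*}
We consider three statements, each of which quantifies over all~$n\in\N$:
\begin{enumerate}[label=($\gap_{\arabic*}$),leftmargin=4.5em]
\item the regressive $n$-trees are well quasi ordered by embeddability,
\item the $n$-trees are well quasi ordered by gap embeddability,
\item for any better quasi order~$Q$, the $n$-trees with labels in~$Q$ are well quasi ordered by gap embeddability.
\end{enumerate}
Let $\rfn_e$ be the uniform reflection principle which says that all $\Pi^1_e$-theorems of $\pitwo$ are true. Our main result (Theorem~\ref{thm:main}) is that $\atr$ proves
\begin{equation*}
\gap_e\leftrightarrow\rfn_e\qquad\text{for }e=1,2,3.
\end{equation*}
We deduce that Thomas's theorem for countable graphs implies~$\rfn_2$. Hence it is unprovable in~$\pitwo$, and so is the conjecture that all countable graphs are well quasi ordered by minors. We also identify the proof theoretic ordinal of $\pitwo$ as the supremum of the maximal order types of regressive $n$-trees. For Thomas's theorem itself we obtain a lower bound only.

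Our lower bounds do not use an ordinal analysis of~$\pitwo$. The idea is to build trees from finite attempts to fill a table with witnesses for $\Sigma^1_2$-statements. Each row of the table stands for one application of comprehension and has a colour of its own. When a row is revised, all later rows are erased, and the gap condition mirrors this discipline. Several ingredients have precursors. A single row resembles the sequences used in~\cite{FPS}, and well foundedness is certified as in A.~Marcone's proof~\cite{marcone-complete} that better quasi orderedness is $\Pi^1_2$-complete. Trees of mind changes are linked to better quasi orders in~\cite{montalban}, while the view of the gap condition as an iterated Kruskal theorem is developed in~\cite{freund-gap}. Our tables need only be complete relative to themselves, in the spirit of H.~Towsner's relative leftmost paths~\cite{towsner-partial}. They play the role that chains of models have in work of L.~Pacheco and K.~Yokoyama~\cite{pacheco-yokoyama}.

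\section{Comprehension via tables}

Fix a set $X\subseteq\N$ and a number $n\geq2$. A \emph{table} is a tuple $Z=(Z_0,\ldots,Z_{n-1})$ of functions $\N\to\N$. Restricting each function to the arguments below~$l$ yields the \emph{finite table} $Z\res l$ of length~$l$. We write $\sqsubseteq$ for the initial segment relation and $l(s)$ for the length of a sequence, and we identify $k$ with $\{0,\ldots,k-1\}$. For $m\leq n$, let $Z[m]$ be the function that sends~$x$ to the code of $\langle X(x),Z_0(x),\ldots,Z_{m-1}(x)\rangle$. With the usual list of the sets $W^X_j$ that are computably enumerable in~$X$, we put
\begin{equation*}
y\prec^Z_jx\quad:\Leftrightarrow\quad\langle x,y,Z\res\max(x,y)\rangle\in W^X_j.
\end{equation*}
In the same way, a finite table~$\tau$ of length~$l$ determines relations $\prec^\tau_j$ on the numbers below~$l$.

A \emph{cell} is a pair $(i,j)\in n\times\N$. It lies in row~$i$ and column~$j$. Suppose that some cells $(i,j)$ are \emph{filled} with tables~$A^{ij}$, called their entries, while the other cells are \emph{blank}. We code this information by the single table~$A$ with
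\begin{equation}\label{eq:code}
A_i(m)=\text{the code of }\{(j,A^{ij}\res(m+1))\,|\,j\leq m\text{ and $(i,j)$ is filled}\}.
\end{equation}
From $A_i$ one can compute which cells in row~$i$ are filled and what their entries are.

Given a strictly increasing sequence $K=(k_r)_{r\in\N}$, we call $f:\N\to\N$ \emph{$K$-bounded} if there is an~$r$ with $f(u)<k_{r+u}$ for all~$u$. Any larger~$r$ will then work as well. Note that $f$ is $K$-bounded precisely when $u\mapsto f(u+1)$ is.

\begin{definition}\label{def:solution}
A \emph{solution} for $X$ and~$n$ is a pair $(A,K)$ as above such that every cell $(i,j)$ satisfies the following:
\begin{enumerate}[label=(S\arabic*)]
\item if $(i,j)$ is filled with entry~$Z$, then $Z[i]=A[i]$ and $\prec^Z_j$ has no $K$-bounded infinite descending sequence,
\item if $(i,j)$ is blank, then $\prec^A_j$ has a $K$-bounded infinite descending sequence.
\end{enumerate}
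The solution is \emph{correct} if all relations $\prec^Z_j$ in~(S1) are well founded. It is \emph{sound} if those with $i<n-2$ have no infinite descending sequence computable from $A[n-2]$.
\end{definition}

Correct solutions are sound. By K\H{o}nig's lemma, being a sound solution is an arithmetical property, provably in~$\aca$.

Let $\psi(w,W)$ be a $\Pi^1_1$-formula with a number and a function variable. The normal form theorem, which holds in~$\aca$ (see~\cite[Section~V.1]{simpson09}), provides trees $T_\psi(w,W)\subseteq\N^{<\omega}$ that have no path precisely when $\psi(w,W)$ holds. Here $\nu\in T_\psi(w,W)$ is decided by $w,\nu$ and~$W\res l(\nu)$. We identify sequences with their codes, where $l(\nu)\leq\nu$. A path is called $K$-bounded if the sequence of its initial segments is. For $m\leq n$ we can compute an index $j=j_\psi(w,m,\nu)$ such that all tables~$Z$ satisfy
\begin{equation*}
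y\prec^Z_jx\quad\Leftrightarrow\quad\nu\sqsubseteq x\text{ and $y\in T_\psi(w,Z[m])$ is an immediate extension of~$x$}.
\end{equation*}
This relation has a ($K$-bounded) infinite descending sequence precisely when the tree has a ($K$-bounded) path through~$\nu$.

\begin{lemma}[$\aca$]\label{lem:rows}
Consider a solution $(A,K)$ and a number $i<n$.
\begin{enumerate}[label=(\alph*)]
\item The Turing jump of $A[i]$ is computable from~$A_i$, by a program that does not depend on the solution.
\item If $T_\psi(w,A[i])$ has a $K$-bounded path, it has a path computable from~$A_i$.
\item If the solution is correct, then $T_\psi(w,A[i])$ has a $K$-bounded path whenever it has a path, and $\{w\,|\,\psi(w,A[i])\}$ is computable from~$A_i$.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose that $\prec^Z_j$ depends on $Z[i]$ only. Then (S1) and~(S2) show that $(i,j)$ is blank precisely when $\prec^A_j$ has a $K$-bounded infinite descending sequence. For~(a), apply this to the relation in which $y\prec x$ holds if $y=x+1$ and a given program with oracle $Z[i]\res x$ does not halt within $x$~steps. If the program diverges, the identity is descending and $K$-bounded. Otherwise there is no infinite descending sequence. For~(b), we learn that $A_i$ computes the set of nodes that lie on $K$-bounded paths. Each such node has an immediate extension of the same kind. For~(c), note that the cell $(i,j_\psi(w,i,\langle\rangle))$ must be blank when the tree has a path.
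\end{proof}

The next result reduces reflection to the existence of solutions. In it, $\theta$ is a fixed formula into which arbitrary numerals may be substituted.

\begin{proposition}[$\atr$]\label{prop:models}
Assume that $\pitwo$ proves $\forall X\exists Y\,\theta(X,Y)$, where $\theta$ is~$\Pi^1_1$. Then there is an~$n$ for which $\aca$ proves that $\exists Y\,\theta(X,Y)$ holds whenever there is a correct solution for $X$ and~$n$. If $\theta$ is arithmetical, we can replace `correct' by `sound'.
\end{proposition}
\begin{proof}
If the claim fails, compactness yields a countable model~$\mathcal M$ of $\aca$ with a nonstandard number~$n$, a set~$X$ that satisfies $\forall Y\,\neg\theta(X,Y)$, and a correct (respectively sound) solution $(A,K)$ for $X$ and~$n$. Let $\mathcal N$ have the same numbers as~$\mathcal M$. Its sets are those that are computable, in the sense of~$\mathcal M$, from $A[m]$ for some standard~$m$. By Lemma~\ref{lem:rows}(a), this is a model of~$\aca$.

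To verify $\Sigma^1_2$-comprehension in~$\mathcal N$, consider a $\Pi^1_1$-formula $\eta(z,Y,U)$. Let the parameter~$U$ be computed from $A[i]$ by a program~$e_0$, where $i$ is standard. For $w=\langle z,e,e_0,i\rangle$, let $\psi(w,W)$ say that $e$ computes a set~$Y$ from~$W$, that $e_0$ computes a set~$U'$ from the first $i+1$ components of~$W$, and that $\eta(z,Y,U')$ holds. We claim
\begin{equation*}
\mathcal N\vDash\exists Y\,\eta(z,Y,U)\quad\Leftrightarrow\quad\begin{cases}
\text{the cell $(i,j_\psi(\langle z,e,e_0,i\rangle,m,\langle\rangle))$ is filled}\\
\text{for some $e$ and some $m$ with $i\leq m\leq n$.}
\end{cases}
\end{equation*}
This suffices, as the right side is arithmetical in~$A_i$.

Given the left side, a witness is computed by some~$e$ from $A[m]$ for a standard $m\geq i$. Then $T_\psi(w,A[m])$ has no path in~$\mathcal N$. By Lemma~\ref{lem:rows}(b) it has no $K$-bounded path in~$\mathcal M$, so that the cell is filled due to~(S2). Conversely, let the cell be filled with entry~$Z$. The whole table~$Z$ is computable from~$A_i$ and hence lies in~$\mathcal N$. By soundness, $T_\psi(w,Z[m])$ has no path in~$\mathcal N$. Thus $\mathcal N$ satisfies $\psi(w,Z[m])$. In view of $Z[i]=A[i]$, this yields the left side.

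Now that $\mathcal N$ is a model of~$\pitwo$, it satisfies $\theta(X,Y)$ for some~$Y$. If $\theta$ is arithmetical, then $\mathcal M$ satisfies $\theta(X,Y)$ as well, which is a contradiction. If the solution is correct, we reach the same conclusion for~$\Pi^1_1$-formulas. Indeed, $\theta(X,Y)$ can be written in the form $\psi(w,A[m])$ with standard~$m$. By parts (b) and~(c) of Lemma~\ref{lem:rows}, a path of the associated tree in~$\mathcal M$ would yield one in~$\mathcal N$.
\end{proof}

\section{Trees of finite attempts}

We keep $X$ and~$n$ fixed and work in~$\aca$. Our aim is to define a directed graph whose infinite paths yield solutions, together with trees whose gap maps yield edges of this graph.

\begin{definition}
A \emph{forecast} at time~$k$ is a pair $p=(\tau,s)$ of a strictly increasing sequence $s=\langle s_0,\ldots,s_m\rangle$ with $s_0=k$ and a finite table~$\tau$ of length~$s_m$. We put
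\begin{equation*}
Y_j(p):=\{x_0\,|\,\text{there is a sequence }x_0\succ^\tau_j\ldots\succ^\tau_jx_m\text{ with $x_u<s_u$ for all $u\leq m$}\}.
\end{equation*}
The relation $\sqsubseteq$ between forecasts is understood componentwise. For a forecast $q=(\tau',s')$ at a time $k'>k$, we set $k\conc q:=(\tau',\langle k\rangle\conc s')$, which is a forecast at time~$k$. We write $p\to q$ if we have $p\sqsubseteq k\conc q$.
\end{definition}

Two facts are immediate, with $p$ and~$q$ as in the definition:
\begin{enumerate}[label=(F\arabic*)]
\item we have $Y_j(p)\subseteq k$, and $p\sqsubseteq p'$ entails $Y_j(p)\supseteq Y_j(p')$,
\item each $x\in Y_j(k\conc q)$ admits an $x'\in Y_j(q)$ with $x'\prec^{\tau'\res k'}_jx$.
\end{enumerate}
One can think of a forecast with $Y_j(p)=\emptyset$ as finite evidence that $\prec_j$ is well founded.

\begin{definition}
Let $a$ be a partial function on $n\times k$ whose values are forecasts at time~$k$. Cells of $n\times k$ outside its domain are called blank. We define a finite table~$\overline a$ of length~$k$ as in~(\ref{eq:code}), with the first component of $a(i,j)$ in place of~$A^{ij}$. We call $a$ a \emph{position} at time~$k$ if each value $a(i,j)=(\tau,s)$ satisfies
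\begin{equation}\label{eq:position}
Y_j((\tau,s))=\emptyset\qquad\text{and}\qquad\overline a_{i'}\sqsubseteq\tau_{i'}\text{ for all }i'<i.
\end{equation}
A position~$a'$ at a later time \emph{continues}~$a$ at $(i,j)\in n\times k$ if this cell is blank in both, or if it is filled in both and we have $a(i,j)\to a'(i,j)$. We write $a\to a'$ if this holds at all cells of~$n\times k$.
\end{definition}

If $a'$ continues~$a$ throughout row~$i$, we get $\overline a_i\sqsubseteq\overline{a'}_i$. Let us order the cells lexicographically. Suppose that $(i,j)$ is blank in~$a$ and that $p=(\tau,s)$ is a forecast at time~$k$ that satisfies~(\ref{eq:position}). The \emph{revision} of $a$ at $(i,j)$ by~$p$ is the position that agrees with~$a$ before $(i,j)$, has value~$p$ at $(i,j)$, and is blank at all later cells. The \emph{weight} of a position is the binary number with digit~$1$ for each blank cell and $0$ for each filled one, where earlier cells are more significant. Revisions lower the weight.

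\begin{definition}\label{def:state}
A \emph{state} at time~$k$ is a pair $v=(a,y)$ of a position at time~$k$ and a family $y=(y_j)_{j<k}$ of subsets of~$k$. Let $d(v)$ be the least $j<k$ such that $y_j$ is empty and $a$ has a blank cell in column~$j$. If there is none, put $d(v):=k$. For a state $v'=(a',y')$ at a later time, we write $v\to v'$ if
\begin{enumerate}[label=(\roman*)]
\item we have $a\to a'$,
\item for $j<k$, each $x\in y_j$ admits an $x'\in y'_j$ with $x'\prec^{\overline{a'}}_jx$,
\item we have $d(v)<d(v')$ or $d(v)=k$.
\end{enumerate}
\end{definition}

Conditions (i) and~(ii) already entail $d(v)\leq d(v')$, because $a$ and~$a'$ have the same blank cells in~$n\times k$, while $y'_j=\emptyset$ forces $y_j=\emptyset$.

\begin{lemma}\label{lem:path}
Consider states $v^0\to v^1\to\ldots$, where $v^r=(a^r,y^r)$ has time~$k_r$. Then $A:=\bigcup_r\overline{a^r}$ and $K:=(k_r)$ form a solution. Furthermore, $a^r(i,j)=(\tau,s)$ entails $\tau\sqsubseteq A^{ij}$ and $s_u=k_{r+u}$ for all $u<l(s)$.
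\end{lemma}
\begin{proof}
A cell $(i,j)$ is either blank in all $a^r$ with $j<k_r$ or filled in all of them. In the second case, write $a^r(i,j)=(\tau^r,s^r)$. The $\tau^r$ converge to a table~$Z=A^{ij}$, and $A$ codes these entries. By~(\ref{eq:position}) we have $Z[i]=A[i]$. From $s^r_0=k_r$ and $s^r_{u+1}=s^{r+1}_u$ we get $s^r_u=k_{r+u}$. So a $K$-bounded infinite descending sequence in $\prec^Z_j$ would make $Y_j(a^r(i,j))$ nonempty for large~$r$. This shows~(S1).

The numbers $d(v^r)$ do not decrease, and they tend to infinity by~(iii). For a blank cell $(i,j)$ we thus find an~$r$ with $j<d(v^r)$, so that $y^r_j$ is nonempty. By~(ii) we can choose numbers $f(u)\in y^{r+u}_j\subseteq k_{r+u}$ that descend in~$\prec^A_j$. This shows~(S2).
\end{proof}

Let $a$ be a position at time~$k$. By a forecast \emph{for}~$a$ we mean a forecast $p\sqsupseteq(\overline a,\langle k\rangle)$. We put $y(p):=(Y_j(p))_{j<k}$ and call $p$ \emph{critical} if $y(p)\neq y(p')$ holds for all proper initial segments $p'$ of~$p$. By~(F1), a chain of critical forecasts for~$a$ has at most $k^2+1$ elements. The longest critical initial segment $[p]$ of~$p$ satisfies $y([p])=y(p)$.

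\begin{definition}\label{def:trees}
For a position~$a$ at time~$k$ and for $i\leq n$, we define an $(n+2)$-tree $t_i(a)$ by recursion on the weight of~$a$, with a side recursion on~$n-i$.
\begin{enumerate}[label=(\alph*)]
\item For $i<n$, the root of $t_i(a)$ has colour~$i$. Its immediate subtrees are $t_{i+1}(a)$ and the trees $t_i(b)$ for all revisions~$b$ of~$a$ at cells in row~$i$.
\item To form $t_n(a)$, start with the critical forecasts for~$a$, ordered by~$\sqsubseteq$ and coloured by~$n$. Give each of them a further child~$p^*$ of colour~$n+1$, which is marked with the state $v=(a,y(p))$. If $d(v)=k$, then $p^*$ is a leaf. Otherwise, take the least~$i$ such that $(i,d(v))$ is blank, and let $b$ be the revision of~$a$ at this cell by~$p$. Then $t_i(b)$ is the only immediate subtree of~$p^*$.
\end{enumerate}
Finally, we put $T_k:=t_0(a)$ for the position~$a$ at time~$k$ in which all cells are blank.
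\end{definition}

Each $T_k$ has finite height, though it may be infinitely branching. The following is the combinatorial core of the paper. The gap map in it is not required to respect the marks in any way.

\begin{proposition}[$\aca$]\label{prop:core}
For $k<k'$, any gap map $h:T_k\to T_{k'}$ sends some vertex with a mark~$v$ to a vertex with a mark~$v'$ such that $v\to v'$.
\end{proposition}
\begin{proof}
Assume that there is no such vertex. For positions $a$ and~$a'$ at times $k$ and~$k'$, write $a\Rightarrow_ia'$ if either $a'$ continues~$a$ at all cells of $n\times k$ in rows up to and including~$i$, or the first cell where it fails to do so lies in row~$i$ and is blank in~$a$. In particular, $a\Rightarrow_na'$ means $a\to a'$. We first observe:
\begin{equation}\label{eq:revise}\tag{$\star$}
\text{if $a\Rightarrow_ia'$ and $a''$ is a revision of~$a'$ in a row $i'\geq i$, then $a\Rightarrow_ia''$.}
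\end{equation}
Only a revision at a cell $(i,j)$ with $j<k$ needs attention. If the first failure for~$a'$ precedes $(i,j)$, it is also the first failure for~$a''$. Otherwise $(i,j)$ is blank in~$a$, since it is blank in~$a'$ and a first failure cannot be filled in~$a$. Then $(i,j)$ is the first failure for~$a''$, and it has the required form.

We now show that the following situation is impossible: $h$ restricts to a gap map from a copy of $t_i(a)$ into a copy of~$t_i(a')$, where $a\Rightarrow_ia'$ holds and $a$ is blank in all rows after~$i$. As $h$ itself is an instance, this will complete the proof. We argue by induction on the weight of~$a$, with a side induction on~$n-i$. For fixed~$h$, the induction statement is arithmetical.

\emph{Case $i<n$.} The root of $t_i(a)$ is sent to a vertex of colour~$i$, which is the root of some~$t_i(a'')$. All vertices of $t_i(a')$ below it have colour at least~$i$. Hence $a''$ arises from~$a'$ by finitely many revisions in rows $i'\geq i$, and (\ref{eq:revise}) yields $a\Rightarrow_ia''$.

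First assume that $a''$ continues~$a$ in all rows up to~$i$. As $a$ is blank in later rows, we get $a\Rightarrow_{i+1}a''$. The root of $t_{i+1}(a)$ has colour~$i+1$, while the roots of all immediate subtrees of $t_i(a'')$ other than $t_{i+1}(a'')$ have colour~$i$. By the gap condition, $h$ restricts to a gap map $t_{i+1}(a)\to t_{i+1}(a'')$. This contradicts the side induction hypothesis.

Now assume that the first failure is at $(i,j)$, which is blank in~$a$ and has a value~$q$ in~$a''$. The forecast $k\conc q$ satisfies~(\ref{eq:position}) for~$a$, due to~(F2) and since $\overline a_{i'}\sqsubseteq\overline{a''}_{i'}$ holds for $i'<i$. Let $b$ be the revision of~$a$ at $(i,j)$ by~$k\conc q$. Then $a''$ continues~$b$ up to and including $(i,j)$, and $b$ is blank afterwards, so that we have $b\Rightarrow_ia''$. As $t_i(b)$ is an immediate subtree of~$t_i(a)$, the map~$h$ restricts to a gap map $t_i(b)\to t_i(a'')$. This contradicts the main induction hypothesis.

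\emph{Case $i=n$.} Here we have $a\to a'$. In both trees, any child of a vertex~$p^*$ has a colour below~$n$. By the gap condition, $h$ must thus send the critical forecasts for~$a$ to critical forecasts for~$a'$. For the same reason, and since forecasts have colour~$n$, we have $h(p^*)=h(p)^*$. Now consider the map
\begin{equation*}
p\mapsto[k\conc h(p)]
\end{equation*}
on the critical forecasts for~$a$. It is well defined because of $\overline a\sqsubseteq\overline{a'}$, and it is monotone with respect to~$\sqsubseteq$. Its iterates on the root form a chain, so that we reach a fixed point~$p$. For $q:=h(p)$ we obtain
\begin{equation*}
p\to q\qquad\text{and}\qquad y(p)=y(k\conc q).
\end{equation*}
By~(F2), the marks $v=(a,y(p))$ of~$p^*$ and $v'=(a',y(q))$ of~$q^*$ satisfy conditions (i) and~(ii) of Definition~\ref{def:state}. Since $v\to v'$ fails, we must have $d(v)=d(v')<k$. So the immediate subtrees of $p^*$ and~$q^*$ have the form $t_{i'}(b)$ and $t_{i'}(b')$, where $b$ and~$b'$ are the revisions of $a$ and~$a'$ at one and the same cell, by $p$ and~$q$ respectively. From $p\to q$ we get $b\to b'$ and hence $b\Rightarrow_{i'}b'$. As $h$ restricts to a gap map $t_{i'}(b)\to t_{i'}(b')$, this contradicts the main induction hypothesis.
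\end{proof}

\section{Solutions via well and better quasi orders}

We continue with fixed $X$ and~$n$. If there is no sound solution, the edges between states can be tracked by two well orders. The first of these is provided by the following lemma.

\begin{lemma}[$\aca$]\label{lem:rho}
There is a function~$\rho$ from states to~$\N$, given by an arithmetical definition in $X$ and~$n$, with the following property: if the solution that arises from $v^0\to v^1\to\ldots$ is not sound, we have $\rho(v^r)>\rho(v^{r+1})$ for some~$r$.
\end{lemma}
\begin{proof}
For a solution $(A,K)$ that is not sound, there is a least triple $(i,j,e)$ such that $i<n-2$, the cell $(i,j)$ has an entry~$Z$, and $e$ computes an infinite $\prec^Z_j$-descending sequence~$f$ from~$A[n-2]$. This property of triples is $\Pi^0_2$ in $A[n-2]$. By two applications of Lemma~\ref{lem:rows}(a), there is a single program that outputs $(i,j)$ and then $f(0),f(1),\ldots$, when given $X$ and any such~$A$ as oracles.

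For a state $v=(a,y)$ at time~$k$, run this program for at most $k$ steps with oracles $X$ and~$\overline a$. Suppose that it outputs a cell with a value $a(i,j)=(\tau,s)$, as well as a number $f(0)<k$. Let $u$ be maximal such that $f(0),\ldots,f(u)$ have been output and lie below~$k$. We define $\rho(v)$ as the largest $t<l(s)$ for which there is a sequence
\begin{equation*}
f(u)=x_0\succ^\tau_j\ldots\succ^\tau_jx_t\quad\text{with $x_w<s_w$ for all $w\leq t$}.
\end{equation*}
In all other cases we put $\rho(v):=0$.

Now take a path as in the lemma, with the notation of Lemma~\ref{lem:path}. For large~$r$, the main case of the definition applies to~$v^r$, with the true $(i,j)$ and~$f$. The associated numbers $u=u_r$ tend to infinity. Pick a large~$r$ with $u_r<u_{r+1}$, and let $x_0,\ldots,x_t$ witness $\rho(v^{r+1})=t$. Then
\begin{equation*}
f(u_r),\ f(u_r+1),\ \ldots,\ f(u_{r+1})=x_0,\ x_1,\ \ldots,\ x_t
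\end{equation*}
descends in~$\prec^Z_j$ and has at least $t+2$ terms. Its first term is below~$k_r$, the other values of~$f$ are below~$k_{r+1}$, and we have $x_w<k_{r+1+w}$. So the term with index~$w$ lies below~$k_{r+w}$. Write $a^r(i,j)=(\tau,s)$ and recall $s_w=k_{r+w}$. As $Y_j((\tau,s))$ is empty, our sequence is shorter than~$s$. It thus witnesses $\rho(v^r)\geq t+1$.
\end{proof}

We shall repeatedly use the following \emph{grafting} operation. Given an $m$-tree, attach trees~$U_x$ as new immediate subtrees to some of its vertices~$x$, and give the new colour~$m$ to all new vertices. A gap map~$h$ between two trees of this form restricts to a gap map between the original trees. By the gap condition, it sends $U_x$ into~$U_{h(x)}$.

Let $\alpha(X,n)$ be the Kleene-Brouwer order on the tree of finite paths $v^0\to\ldots\to v^r$ along which $\rho$ does not decrease. This order has an arithmetical definition.

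\begin{proposition}[$\aca$]\label{prop:ordinal-labels}
If there is no sound solution for $X$ and~$n$, then $\alpha=\alpha(X,n)$ is a well order, and there is a sequence of $(n+4)$-trees of finite height with labels in $\alpha+\omega$ in which no tree has a gap map into a later one.
\end{proposition}
\begin{proof}
Lemmas~\ref{lem:path} and~\ref{lem:rho} show that $\alpha$ is a well order. Let $o(v)\in\alpha$ be the least path that ends in~$v$. If we have $v\to v'$ and $\rho(v)\leq\rho(v')$, we can extend this path by~$v'$, which yields $o(v)>o(v')$. To each vertex of~$T_k$ with a mark~$v$, graft a leaf of colour~$n+2$ with label~$o(v)$, and then a leaf of colour~$n+3$ with label $\alpha+\rho(v)$. Give the least label to all other vertices. Now the claim follows from Proposition~\ref{prop:core}.
\end{proof}

\begin{corollary}[$\aca$]\label{cor:sound}
Assume that, for every~$m$, any infinite sequence of $m$-trees contains a tree with a gap map into a later one. Then all $X$ and~$n$ admit a sound solution. In particular, this follows from~$\gap_2$.
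\end{corollary}
\begin{proof}
Otherwise, take the trees from the previous proposition. Replace each label~$\gamma$ by grafting the tree $U(\gamma)$ of finite descending sequences below~$\gamma$. It remains to see that a strictly increasing map $h:U(\gamma)\to U(\delta)$ forces $\gamma\leq\delta$. For $\delta<\gamma$, the iterates of $\sigma\mapsto\langle\delta\rangle\conc h(\sigma)$ on the root would yield an infinite branch of~$U(\gamma)$.
\end{proof}

To obtain correct solutions, we must turn the graph of states into a partial order. This is achieved by a construction of M.~Pouzet~\cite{pouzet}, which is also used in~\cite{FPS,marcone-complete}. We include a proof because we need a version of complexity~$\Pi^1_2$, in which the barrier is merely restricted. For a barrier~$B$ and an infinite subset~$H$ of its base, put $B|H:=\{s\in B\,|\,s\subseteq H\}$. By the Ramsey theorem we mean the clopen one, which is available in~$\atr$ (see~\cite{marcone-survey}).

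Given an irreflexive relation~$\to$ on~$\N$, we define by recursion on~$y$ that
\begin{equation*}
x\leq_*y\quad:\Leftrightarrow\quad x=y,\text{ or $x<y$ and there is no $z\leq_*x$ with $z\to y$}.
\end{equation*}
An induction on~$y$ shows that $w\leq_*x\leq_*y$ entails $w\leq_*y$. So we have a partial order, in which $x\to y$ entails $x\not\leq_*y$.

\begin{lemma}[$\pione$]\label{lem:pouzet}
If there is a $\leq_*$-bad array on a barrier~$B$, then there are an infinite~$H$ and a map $G:B|H\to\N$ with $G(s)\to G(t)$ for all $s\tl t$.
\end{lemma}
\begin{proof}
We construct $H=\{h_0<h_1<\ldots\}$ and a bad array~$G$ on $B|H$ in stages. At stage~$m$, choose $h_m$ and then the finitely many values $G(s)$ with $\max s=h_m$. Do this so that the data can still be extended to a bad array on a restriction of~$B$ whose base begins with $h_0,\ldots,h_m$. Subject to this, make the sum of the new values minimal.

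There is no bad array~$G'$ on $B|H'$ with $H'\subseteq H$ and $G'(s)<_*G(s)$ for all~$s$. Otherwise, let $h_m$ be the least value of $\max s$ on~$B|H'$. Extend $G'$ to the base $H'\cup\{h_0,\ldots,h_m\}$ by the values of~$G$. For $s\tl t$ on this base, $s\subseteq H'$ entails $t\subseteq H'$, while $s\not\subseteq H'$ entails $G'(s)=G(s)\not\leq_*G(t)\geq_*G'(t)$. So the extension is bad, against the choice at stage~$m$.

By the Ramsey theorem, we can shrink~$H$ so that $G(s)<G(t)$ holds in~$\N$ for all $s\tl t$. As $G$ is bad, we find $z(s,t)\leq_*G(s)$ with $z(s,t)\to G(t)$. For each~$s$ there are only finitely many possible values. We may thus shrink~$H$ so that $z(s,t)=z(s)$ does not depend on~$t$. To do so, select the elements one by one, and after each selection apply the Ramsey theorem to the remaining set, once for each~$s$ that has just been completed. The array~$z$ is bad, as $z(s)\leq_*z(t)\leq_*G(t)$ would contradict $z(s)\to G(t)$. By the previous paragraph and the Ramsey theorem, $z$ coincides with~$G$ on a smaller base.
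\end{proof}

\begin{proposition}[$\atr+\rfn_2$]\label{prop:correct}
If $\gap_3$ holds, then all $X$ and~$n$ admit a correct solution.
\end{proposition}
\begin{proof}
Enumerate the states, and form the order~$\leq_*$ from the relation~$\to$ between them. View the marks of~$T_k$ as labels, and give a fixed label to the other vertices. By Proposition~\ref{prop:core} and~$\gap_3$, the order~$\leq_*$ is no better quasi order. Lemma~\ref{lem:pouzet} is a $\Pi^1_2$-statement and hence available by~$\rfn_2$. We obtain a map~$G$ from a barrier~$B$ to the states with $G(s)\to G(t)$ for $s\tl t$.

For an infinite subset~$H$ of the base, let $s^r\in B$ be the initial segment of the set that results when the first $r$ elements of~$H$ are removed. By Lemma~\ref{lem:path}, the path $G(s^0)\to G(s^1)\to\ldots$ yields a solution $(A_H,K_H)$. Any $s,t\in B$ with $\max s<\min t$ occur in this order in some sequence~$(s^r)$. So the finite table of $G(s)$ is an initial segment of that of~$G(t)$. It follows that $A=A_H$ does not depend on~$H$.

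If at least $r$ elements of the base lie below $\min t$, we have $t=s^r$ for a suitable~$H$, so that the time of $G(t)$ is at least~$r$. Hence any given function is $K_H$-bounded when $H$ is sufficiently sparse. Now~(S1) shows that the solutions $(A,K_H)$ are correct.
\end{proof}

\section{From finite height to finite trees}

We show that infinitely branching trees of finite height have finite descriptions. These are related to the iterated ideals of~\cite{pakhomov-solda}. A pointer acts as a bound variable, somewhat as in Towsner's polymorphic ordinal notations~\cite{towsner-polymorphic}.

In this section, all ordinals are at most some fixed limit $\lambda<\varepsilon_0$. For each $\gamma>0$, fix a weakly increasing sequence of successor ordinals $\gamma(m)$ with supremum~$\gamma$, where $\gamma(m)=\gamma$ if $\gamma$ is a successor.

\begin{definition}
A \emph{pattern} is a regressive $n$-tree~$S$ whose labels are nonzero ordinals, with a successor at the root. Its \emph{expansion} $S^\infty$ consists of the pairs $(x,\sigma)$ with $x\in S$ and $\sigma\in\N^{|x|}$, where $(x,\sigma)\leq(x',\sigma')$ means $x\leq x'$ and $\sigma\sqsubseteq\sigma'$. The colour of $(x,\sigma)$ is~$c(x)$. Its label is $\ell(x)(\sigma_{|\pi(x)|})$, except that the root keeps its label from~$S$.
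\end{definition}

\begin{lemma}\label{lem:lift}
Let $h$ be a gap map between the labelled trees that underlie patterns $S$ and~$S'$. Assume that $h(\pi(x))\leq\pi(h(x))$ holds whenever $x$ is not the root and $\ell(x)=\ell(h(x))$. Then there is a gap map $S^\infty\to S'^\infty$ of the form $(x,\sigma)\mapsto(h(x),\sigma')$.
\end{lemma}
\begin{proof}
Choose $m$ so that $\ell(x)<\ell(h(x))$ always entails $\ell(x)\leq\ell(h(x))(m)$. For $e<|h(x)|$ we put
\begin{equation*}
\sigma'_e:=\max\big(\{m\}\cup\{\sigma_{|z|}\,|\,z<x\text{ and }|h(z)|\leq e\}\big).
\end{equation*}
This value does not change when $(x,\sigma)$ is replaced by a vertex above it. So our map is strictly increasing, and it inherits the conditions on colours from~$h$. For $\ell(x)<\ell(h(x))$, labels are respected by the choice of~$m$. Now assume $\ell(x)=\ell(h(x))$. If $x$ is the root, this ordinal is a successor and equals both labels. Otherwise we can take $z=\pi(x)$ to get $\sigma_{|\pi(x)|}\leq\sigma'_{|\pi(h(x))|}$.
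\end{proof}

For labelled trees of finite height, write $S\preccurlyeq T$ if there is a gap map that preserves depths. This means that the roots have the same colour, that the root label of~$S$ is at most that of~$T$, and that each immediate subtree of~$S$ is $\preccurlyeq$-below one of~$T$.

In the next two proofs we use $\Sigma^1_1$-choice and induction for arbitrary formulas. This is justified because our goal, Proposition~\ref{prop:patterns}, is a $\Pi^1_2$-statement, while $\atr$ proves that each set lies in a coded $\omega$-model of $\Sigma^1_1$-choice (see~\cite[Section~VIII.4]{simpson09}).

Given well orders $\Lambda_0,\ldots,\Lambda_r$, let $\mathcal F$ consist of the finite $n$-trees in which each vertex~$x$ has depth at most~$r$ and a label from~$\Lambda_{|x|}$. A \emph{scheme} is defined in the same way, except that $x$ carries a nonempty subset of~$\Lambda_{|x|}$. We obtain its \emph{instances} by choosing one element at each vertex.

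\begin{lemma}\label{lem:schemes}
For each $D\subseteq\mathcal F$ there are finitely many schemes whose instances together have the same downward closure as~$D$ in $(\mathcal F,\preccurlyeq)$.
\end{lemma}
\begin{proof}
We use induction on~$r$. By iterating Higman's lemma, one sees that $\mathcal F$ is a well quasi order. In such an order, each downward closed set is a finite union of directed sets. So we may assume that $D$ is nonempty and directed. Then all roots in~$D$ have the same colour. Form a scheme~$U$ with a root of this colour, which carries the set of all root labels from~$D$. Its immediate subtrees are the schemes that the induction hypothesis provides for the set of immediate subtrees of members of~$D$. There are none when $r=0$.

Each instance of~$U$ lies below a member of~$D$, since $D$ is directed and the instance has finitely many immediate subtrees. Conversely, each member of~$D$ lies below an instance of~$U$, since it has finitely many immediate subtrees and the instances of any one scheme form a directed set.
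\end{proof}

\begin{proposition}[$\atr$]\label{prop:patterns}
If $T$ is an $n$-tree of finite height whose labels are successor ordinals, there is a pattern~$S$ with $T\preccurlyeq S^\infty\preccurlyeq T$.
\end{proposition}
\begin{proof}
We argue by induction on the height, where a single vertex is a pattern already. Let $D$ be a set of patterns whose expansions are equivalent to the immediate subtrees of~$T$. We identify patterns of bounded height with the elements of~$\mathcal F$ for the following well orders. Let $\Lambda_0$ consist of the successor ordinals. For $d>0$, let $\Lambda_d$ consist of the pairs $(\gamma,e)$ with $\gamma>0$ and $e<d$ in lexicographic order, where a vertex~$x$ is given the pair $(\ell(x),|\pi(x)|)$. By Lemma~\ref{lem:lift}, an inequality $S\preccurlyeq S'$ in~$\mathcal F$ entails $S^\infty\preccurlyeq S'^\infty$.

Apply Lemma~\ref{lem:schemes} to~$D$, and consider one of the resulting schemes~$U$. Call a vertex of~$U$ \emph{settled} if its set has a maximum. At any other vertex~$x$, the ordinals that occur in the set have no maximum, so that their supremum~$\gamma_x$ is a limit. Let $U(m)$ be the pattern that takes the maximum at each settled vertex, and in which any other vertex~$x$ has label $\gamma_x(m)$ and points to the root (unless it is the root). The patterns $U(m)$ for $m\in\N$ have the same downward closure as the instances of~$U$.

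Now let $S$ have a root with the same colour and label as the root of~$T$, and an immediate subtree of shape~$U$ for each of our schemes. Settled vertices retain the label and pointer given by their maximum, where a settled root of~$U$ points to the root of~$S$. Any other vertex~$x$ receives the label~$\gamma_x$ and points to the root of~$S$. The immediate subtrees of~$S^\infty$ are then precisely the trees~$U(m)^\infty$. These have the same downward closure as the immediate subtrees of~$T$, as required.
\end{proof}

\begin{corollary}[$\atr$]\label{cor:finite}
Assume $\gap_1$. Then any infinite sequence of $n$-trees of finite height with labels below $\lambda<\varepsilon_0$ contains a tree with a gap map into a later one.
\end{corollary}
\begin{proof}
Increase all labels by one, and choose a pattern for each tree by the previous proposition and $\Sigma^1_1$-choice. For $\gamma=\omega^{\gamma_1}+\ldots+\omega^{\gamma_l}$ in Cantor normal form, let $V(\gamma)$ be the finite tree with immediate subtrees $V(\gamma_1),\ldots,V(\gamma_l)$. A familiar induction shows that an infimum preserving embedding $V(\gamma)\to V(\delta)$ forces $\gamma\leq\delta$. In each pattern, replace the labels~$\gamma$ by grafting the trees~$V(\gamma)$, and let the new vertices point to their parents. Now $\gap_1$ yields an embedding between two of the resulting regressive trees. Its restriction satisfies the assumption of Lemma~\ref{lem:lift}. We get a gap map between the expansions and hence between the given trees.
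\end{proof}

\section{Upper bounds via minimal bad arrays}

For each fixed number of colours, we now prove our three statements in~$\pitwo$. The first two results adapt standard arguments (see~\cite{nash-williams,simpson-bqo,thomas}), which we present in order to track the axioms.

We view arrays as continuous functions~$F$ on the infinite subsets~$H$ of some infinite base. Such an array is bad if we have $F(H)\not\leq F(H^-)$ for all~$H$, where $H^-=H\setminus\{\min H\}$. A partial ranking of a quasi order is a well founded partial order~$\leq'$ that is contained in it. By~\cite[Theorem~1.3]{FPS}, the following is provable in~$\pitwo$: each bad array~$F_0$ admits a bad $F\leq'F_0$ such that there is no bad $F'<'F$. Here arrays are compared pointwise, and the base may always be shrunk. By the Ramsey theorem, a bad array in a binary product has a component that is bad on a smaller base.

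\begin{lemma}[$\pitwo$]\label{lem:sequences}
Let $F$ be a bad array of sequences of length at most~$\omega$ in a quasi order, compared as in Higman's lemma. On a smaller base there is a bad array~$G$ such that $G(H)$ is always an entry of~$F(H)$.
\end{lemma}
\begin{proof}
We may assume that $F$ is minimal for the ranking by initial segments. If $F(H)$ is infinite, then some finite initial segment fails to embed into~$F(H^-)$, as one sees by embedding greedily. If all values were infinite, the shortest such segments would form a smaller bad array. By the Ramsey theorem, we may thus assume that all values are finite. They are nonempty, so that we can write $F(H)=F'(H)\conc\langle G(H)\rangle$. The array $(F',G)$ is bad in the product, while no restriction of~$F'$ is bad.
\end{proof}

Let us say that an array~$F$ of labelled trees \emph{has bad labels} if there is a bad array~$G$ on a smaller base such that $G(H)$ is always a label that occurs in~$F(H)$.

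\begin{proposition}\label{prop:upper}
For each~$n$, the theory $\pitwo$ proves that any array of $n$-trees with labels in a quasi order~$Q$ has bad labels if it is bad for gap embeddability.
\end{proposition}
\begin{proof}
We use external induction. There are no $0$-trees. For the step, let $F$ be a bad array of $(n+1)$-trees. A \emph{cone} is the subtree at and above a vertex of a tree in the range of~$F$. Gap embeddability on the countable set of cones exists by $\Pi^1_1$-comprehension. Call a cone \emph{low} if its root has colour~$0$. We claim that any bad array~$F'$ of cones either has bad labels or admits a bad array~$G$ such that $G(H)$ is always a low cone that is properly contained in~$F'(H)$. By the Ramsey theorem, it suffices to treat two cases.

First assume that no value of~$F'$ is low. For such a value~$C$, form an $n$-tree~$C^\circ$ by removing all low cones and decreasing the remaining colours by one. Label each remaining vertex by its old label together with a sequence that lists the cones at its children of colour~$0$. A gap embedding $C^\circ\to D^\circ$ for the product order on these labels extends to a gap embedding $C\to D$. So the array $H\mapsto F'(H)^\circ$ is bad. The claim follows from the induction hypothesis and Lemma~\ref{lem:sequences}.

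Now assume that all values are low. Replace each of them by the pair of its root label and the sequence of its immediate subtrees. This array is still bad. By Lemma~\ref{lem:sequences}, we get bad labels or a bad array of immediate subtrees. In the latter case, we may assume that all or none of them are low. Then we are done or can apply the first case.

Suppose that $F$ does not have bad labels. By the claim we get a bad array of low cones inside the values of~$F$. Inclusion is a partial ranking of the low cones, since the trees are well founded and the gap condition is void for colour~$0$. So we may take this array to be minimal. Another application of the claim yields a contradiction.
\end{proof}

\begin{corollary}\label{cor:instances}
For each~$n$, the theory $\pitwo$ proves the instances of $\gap_1$, $\gap_2$ and $\gap_3$ with $n$ colours. The proofs depend primitive recursively on~$n$.
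\end{corollary}
\begin{proof}
For $\gap_3$ and hence for~$\gap_2$, this is immediate by the proposition. Given a regressive $n$-tree~$S$, we define an $(n+1)$-tree~$S^\sharp$ with labels in the better quasi order~$\N$. It has vertices $(x,\sigma)$ with $\sigma\in\N^{|x|}$, which receive the colour~$c(x)$ and the label~$\sigma_{|\pi(x)|}$, or the label~$0$ at the root. The children of $(x,\sigma)$ are auxiliary vertices $[y,\sigma]$ with colour~$n$ and label~$0$, one for each child~$y$ of~$x$. The children of $[y,\sigma]$ are the vertices $(y,\sigma\conc\langle m\rangle)$ for $m\in\N$.

It suffices to turn a gap embedding $g:S^\sharp\to T^\sharp$ into an embedding $h:S\to T$. By recursion on~$|x|$, choose sequences~$\sigma^x$ and write $g(x,\sigma^x)=(h(x),\tau^x)$. For a child~$y$ of~$x$, we take $\sigma^y:=\sigma^x\conc\langle m_x\rangle$, where $m_x$ exceeds all entries of~$\tau^x$. By the gap condition for colour~$n$, the vertices $[y,\sigma^x]$ are sent to children of $(h(x),\tau^x)$, which are distinct for distinct~$y$. It follows that $h$ is a gap embedding. For $z=\pi(x)$, the label of $(x,\sigma^x)$ is~$m_z$, so that we have $m_z\leq\tau^x_{|\pi(h(x))|}$. The first $|h(z)|$ entries of~$\tau^x$ form the sequence~$\tau^z$ and hence lie below~$m_z$. This yields $h(z)\leq\pi(h(x))$.
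\end{proof}

\section{Reflection and graph minors}

We can now assemble our main result.

\begin{theorem}[$\atr$]\label{thm:main}
For $e=1,2,3$, the statement $\gap_e$ is equivalent to~$\rfn_e$.
\end{theorem}
\begin{proof}
Each instance of $\gap_e$ is a $\Pi^1_e$-statement. So $\rfn_e$ implies~$\gap_e$, by Corollary~\ref{cor:instances}. We prove the converse implications in the order $e=2,3,1$.

Assume $\gap_2$, and let $\pitwo$ prove $\forall X\exists Y\,\theta(X,Y)$ with arithmetical~$\theta$. Take $n$ as in Proposition~\ref{prop:models}. For a given~$X$, Corollary~\ref{cor:sound} provides a sound solution. A coded $\omega$-model of $\aca$ that contains $X$ and this solution must contain a set~$Y$ with $\theta(X,Y)$.

Next, assume~$\gap_3$. We get $\gap_2$ and hence~$\rfn_2$, so that Proposition~\ref{prop:correct} provides correct solutions. By Lemma~\ref{lem:rows}(c) with $i=0$, we obtain $\Pi^1_1$-comprehension. Thus each set lies in a coded $\beta$-model (see~\cite[Section~VII.2]{simpson09}). With such a model, the previous argument applies to $\Pi^1_1$-formulas~$\theta$.

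Finally, assume~$\gap_1$, and let $\pitwo$ prove $\forall X\,\theta(X)$ with arithmetical~$\theta$. By Propositions~\ref{prop:models} and~\ref{prop:ordinal-labels}, there is an~$n$ for which $\aca$ proves the following: if $\theta(X)$ fails, then there is no sound solution for $X$ and~$n$, and $\alpha(X,n)$ is a well order. This $\Pi^1_1$-statement is true, as $\omega$-models of $\aca$ exist. We now invoke Gentzen's bound~\cite{gentzen}: if $\aca$ proves that an arithmetically defined linear order is well founded for all values of a set parameter, then each of these orders embeds into an ordinal below~$\varepsilon_0$. The usual proof by cut elimination and the boundedness lemma (see~\cite{pohlers}) can be carried out in~$\atr$, with the diagram of the parameter among the axioms. Apply this to the order that equals $\alpha(X,n)$ when $\theta(X)$ fails and is empty otherwise. For a counterexample~$X$, we learn that $\alpha(X,n)+\omega$ embeds into some $\lambda<\varepsilon_0$. But then Proposition~\ref{prop:ordinal-labels} contradicts Corollary~\ref{cor:finite}.
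\end{proof}

To pass to graphs, we express colours by the sizes of separators. This idea is due to Friedman, Robertson and Seymour~\cite{FRS} in the finite case. Recall that $\Gamma$ is a minor of~$\Gamma'$ if there are disjoint nonempty connected sets $B_u\subseteq\Gamma'$ for the vertices $u\in\Gamma$ such that $B_u$ and~$B_{u'}$ are joined by an edge whenever $u$ and~$u'$ are.

\begin{proposition}[$\aca$]\label{prop:graphs}
With each $n$-tree~$T$ one can uniformly associate a countable graph $\Gamma(T)$ of tree-width at most~$4n$ without infinite paths, such that there is a gap map $S\to T$ whenever $\Gamma(S)$ is a minor of~$\Gamma(T)$.
\end{proposition}
\begin{proof}
Increase all colours by one and add a new root of colour~$0$. It suffices to find a gap map between the modified trees. For each vertex~$x$, take a clique~$C_x$ with $3n+1-c(x)\geq2n+1$ vertices. In it, fix disjoint sets $L_x$ and~$R_x$ of sizes $c(x)$ and~$n$. For each child~$y$ of~$x$, join $L_y$ to~$R_x$ by a matching~$M_y$ with $c(y)$ edges. This defines~$\Gamma(T)$. The clique at the root and the sets $C_y\cup R_x$ form a tree-decomposition of width at most~$4n$. As the cliques are finite, an infinite path would yield an infinite branch of~$T$. By the \emph{part above}~$z$ we mean the union of the cliques $C_{z'}$ with $z'\geq z$.

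Let sets $B_u$ witness that $\Gamma(S)$ is a minor of~$\Gamma(T)$, and fix $x\in S$. Consider $z\in T$ other than the root. The edges in~$M_z$ have at most $2n$ ends, so some $B_u$ with $u\in C_x$ contains none of these. This set and all its neighbours lie on one side of~$M_z$. Hence all $B_{u'}$ with $u'\in C_x$ meet that side, which does not depend on the choice of~$u$. Say that $x$ \emph{enters}~$z$ if the side in question is the part above~$z$. Starting at the root of~$T$, move to a child that $x$ enters for as long as possible. Let $h(x)$ be the vertex at which this stops. Each $B_u$ with $u\in C_x$ meets the part above~$h(x)$ but is not contained in the part above any child. Being connected, it meets~$C_{h(x)}$.

By counting, we get $c(h(x))\leq c(x)$, so that the root is sent to the root. Also, $h$ is injective, because of $2(2n+1)>3n+1$.

Consider a child~$y$ of~$x$ in~$S$. For each edge $uu'\in M_y$, call $B_u\cup B_{u'}$ a \emph{link} of~$y$. The $c(y)$ links are disjoint and connected, and each meets both $C_{h(x)}$ and~$C_{h(y)}$. By induction on~$|y|$, we show that $h(x)<h(y)$ holds, that $h(x)<z\leq h(y)$ entails $c(z)\geq c(y)$, and that the links of~$y$ cover~$L_{h(y)}$.

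The set $L_{h(x)}$ is empty or covered by the links of~$x$. These are disjoint from the links of~$y$, since $M_x$ and~$M_y$ have no end in common. So the links of~$y$ avoid $L_{h(x)}$ and remain in the part above~$h(x)$. This yields $h(x)<h(y)$. For $h(x)<z\leq h(y)$, each link meets~$L_z$, so that we have $c(z)\geq c(y)$. With $z=h(y)$ we obtain $c(h(y))=c(y)$, and the links cover~$L_{h(y)}$. Thus $h$ is a gap map.
\end{proof}

We close with the consequences that were announced in the introduction.

\begin{corollary}
Consider Thomas's theorem that, for every~$w$, the countable graphs of tree-width at most~$w$ are well quasi ordered by the minor relation. Over~$\atr$ it implies~$\rfn_2$, even when it is restricted to graphs without infinite paths. Neither this theorem nor any of the statements $\gap_e$ is provable in~$\pitwo$.
\end{corollary}
\begin{proof}
By Proposition~\ref{prop:graphs}, Thomas's theorem yields the assumption of Corollary~\ref{cor:sound}. We then obtain $\rfn_2$ as in the proof of Theorem~\ref{thm:main}. Each $\rfn_e$ implies the consistency of~$\pitwo$, so that G\"odel's second incompleteness theorem applies.
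\end{proof}

Pacheco and Yokoyama~\cite[Theorem~1]{pacheco-yokoyama}, refining a result of L.~Ko{\l}odziejczyk and H.~Michalewski~\cite{KM}, have shown that $\rfn_3$ is equivalent over $\aca$ to determinacy for all finite levels of the difference hierarchy over $\Sigma^0_2$-sets. By Theorem~\ref{thm:main}, this determinacy principle is equivalent to $\gap_3$ over~$\atr$.

The proof theoretic ordinal of a theory is the supremum of the order types of its provably well founded primitive recursive linear orders. The maximal order type of a well quasi order coincides with the rank of its tree of finite bad sequences (see~\cite{kriz-thomas}).

\begin{corollary}
Let $o_n$ be the maximal order type of the regressive $n$-trees, and let $\delta$ be the proof theoretic ordinal of~$\pitwo$. Then we have $o_n<\delta$ for all~$n$, as well as $\sup_no_n=\delta$.
\end{corollary}
\begin{proof}
For each~$n$, the Kleene-Brouwer order on the tree of bad sequences is primitive recursive, and it is provably well founded by Corollary~\ref{cor:instances}. This yields $o_n<\delta$. If the supremum was below~$\delta$, a single provable well order would admit a family of rank functions for all these trees. The existence of such a family would be a true $\Sigma^1_1$-sentence~$\varphi$. The theory $\pitwo+\varphi$ would prove $\gap_1$ and hence~$\rfn_1$. By reflection for $\neg\varphi$, it would prove its own consistency. This is impossible, since its axioms are true.
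\end{proof}

\end{document}
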